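\documentclass[11pt]{amsart}
\usepackage[margin=2.3cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amssymb}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\HH}{\mathcal H}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\dist}{\operatorname{dist}}

\title[Sloshing frequencies and nodes]{Simplicity of the sloshing frequencies and the nodes of sloshing modes in two dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that all eigenvalues of the two-dimensional sloshing problem are
simple, for every simply connected container that lies below its free
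surface and has no cusps at the two contact points. This settles the
simplicity conjecture for sloshing frequencies. Moreover, the \(n\)-th
nonconstant mode has exactly \(n\) nodes on the free surface. These nodes
are simple and strictly interlace with the zeros of the stream function,
and no mode vanishes at a contact point. Neither John's condition nor any
smoothness of the walls is required. In contrast, one submerged body can
make the fundamental frequency multiple.
\end{abstract}

\maketitle

\section{Main results and related work}\label{sec:intro}

\subsection{Main results}
We identify \((x,y)\in\RR^2\) with \(z=x+iy\). Let \(F=(a,b)\) be a bounded
interval of the real axis. A \emph{container} with \emph{free surface} \(F\)
is a simply connected domain \(W\subset\{y<0\}\) that contains an open
triangle with base \(F\). The triangle excludes cusps at the \emph{contact
points} \(a\) and \(b\). The domain may be unbounded, and its walls may be
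rough or overhanging. Small oscillations of an ideal liquid filling \(W\)
are described by the \emph{sloshing problem}
\[
 \Delta u=0\ \text{ in }W,\qquad
 u_y=\nu u\ \text{ on }F,\qquad
 \partial_{\mathbf n}u=0\ \text{ on }\partial W\setminus\overline F.
\]
Here \(u\) is the velocity potential, \(\nu\) is proportional to the squared
frequency, and \(u(x,0)\) is proportional to the elevation of the surface.

We use the weak formulation. Let \(\HH(W)\) consist of the real functions
\(u\in H^1_{\rm loc}(W)\) with \(\nabla u\in L^2(W)\). For bounded Lipschitz
domains this space is \(H^1(W)\). A nonzero \(u\in\HH(W)\) is an
eigenfunction with eigenvalue \(\nu\) if
\begin{equation}\label{eq:weak}
 \int_W\nabla u\cdot\nabla\varphi\dd x\dd y=\nu\int_Fu\varphi\dd x
 \qquad\text{for all }\varphi\in\HH(W).
\end{equation}
Listed with multiplicity, the eigenvalues form a sequence
\(0=\nu_0<\nu_1\le\nu_2\le\cdots\to\infty\); see Section~\ref{sec:strip}.

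\begin{theorem}[Simplicity of the spectrum]\label{th:simple}
For every container, all sloshing eigenvalues are simple:
\[
 0=\nu_0<\nu_1<\nu_2<\cdots.
\]
\end{theorem}

Let \(u_n\) be an eigenfunction for \(\nu_n\). Its \emph{stream function}
\(v_n\) is the harmonic conjugate of \(u_n\) normalized by
\(v_n(x,0)=-\nu_n\int_a^xu_n(t,0)\dd t\). Both functions are smooth on
\(W\cup F\).

\begin{theorem}[Nodes of the sloshing modes]\label{th:nodes}
Let \(W\) be a container and let \(n\ge1\).
\begin{enumerate}
\item The function \(u_n(\cdot,0)\) extends continuously to \([a,b]\), and
\((-1)^nu_n(a,0)\,u_n(b,0)>0\).
\item It has exactly \(n\) zeros \(x_1<\cdots<x_n\) in \(F\), all simple.
\item The function \(v_n(\cdot,0)\) has exactly \(n-1\) zeros
\(x_1'<\cdots<x_{n-1}'\) in \(F\), all simple, and
\[
 a<x_1<x_1'<x_2<\cdots<x_{n-1}'<x_n<b.
\]
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:main}
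Let \(W\) be a container.
\begin{enumerate}
\item The stream function \(v_1\) has no zeros in \(W\cup F\).
\item If \(W\) and \(F\) are symmetric about the \(y\)-axis, then
\(u_n(-x,y)=(-1)^nu_n(x,y)\) for every \(n\). Thus symmetric and
antisymmetric modes alternate, and the fundamental mode is antisymmetric.
\end{enumerate}
\end{corollary}

Simple connectivity is needed in both theorems. For
\(0<\varepsilon\le\frac14\), consider a rectangular tank with a submerged
block,
\begin{equation}\label{eq:block}
 W_\varepsilon=\bigl((-1,1)\times(-1,0)\bigr)\setminus
 \bigl([-\tfrac12,\tfrac12]\times[-\tfrac12,-\varepsilon]\bigr),
 \qquad F=(-1,1).
\end{equation}

\begin{theorem}[A submerged body]\label{th:block}
There is an \(\varepsilon\in(0,\frac14)\) for which \(\nu_1=\nu_2\) in
\(W_\varepsilon\). For all sufficiently small \(\varepsilon\), every
eigenfunction for \(\nu_1\) is even in \(x\) and changes sign at least twice
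on \(F\).
\end{theorem}

\subsection{Historical background and related work}
The sloshing problem is classical; see Lamb~\cite[Chapter~IX]{Lamb} and the
survey of Fox and Kuttler~\cite{FK}, where conformal mapping is among the
standard tools. Courant's argument shows that \(u_n\) has at most \(n+1\)
nodal domains in \(W\), and hence at most \(2n\) sign changes on \(F\).
Kuttler~\cite{Kuttler} asserted that every nodal line joins the free surface
to the walls, which would reduce \(2n\) to \(n\). Kozlov, Kuznetsov, and
Motygin~\cite{KKM} disproved this assertion by constructing a mode with a
nodal line that has both ends on \(F\). Theorem~\ref{th:nodes} shows that
the number of nodes is nevertheless \(n\).

The same authors proved that \(\nu_1\) is simple and that \(v_1\) has one
sign. Their corrected proof~\cite{KKMcorr} assumes \emph{John's condition},
which says that \(W\) lies in the vertical strip below \(F\). For related
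classes of domains, Kulczycki and Kuznetsov~\cite{KK} studied the extrema of
\(u_1\) on \(F\). The conjecture that all eigenvalues are simple is
associated with~\cite{KKM}; see also Girouard and Polterovich~\cite{GP} and
Levitin, Parnovski, Polterovich, and Sher~\cite{LPPS}. Under assumptions on
the corners, the two-term asymptotics in~\cite{LPPS} imply that all but
finitely many eigenvalues are simple. The general topological bounds for
Steklov-type problems~\cite{KKP} allow the multiplicity of \(\nu_n\) to grow
linearly in \(n\). We know of no earlier proof of Theorem~\ref{th:simple} or
Theorem~\ref{th:nodes} for general containers. As in~\cite{KKM}, the liquid
is assumed to lie below the level of \(F\). Domains that rise above this
level are not treated here.

Our strategy comes from the work of Kabluchko and Marynych~\cite{KM} on the
zeros of \(\sum_k\binom nk^\gamma z^k\). They consider a nonlocal equation
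involving a power of \(D=x\,{\rm d}/{\rm d}x\) and test it against the
derivative of the solution. At a double zero, the nonlocal term has one sign
by their Lemma~2.1, while integration by parts gives the remaining term the
opposite sign. Zeros therefore cannot collide, and their number is found by
deformation to an explicit case. We follow this scheme, with
Lemma~\ref{lem:key} in place of their inequality. The sign of the remaining
term comes from Bieberbach's bound \(|a_2|\le2\), whose constant is exactly
the one that Lemma~\ref{lem:key} requires.

Related arguments are known for the fractional Laplacian. Simplicity on an
interval was deduced from an identity of Rellich--Pohozaev type by Fall,
Ghimenti, Micheletti, and Pistoia~\cite{FGMP}; see
Kwa\'snicki~\cite{Kw} for a short version and Kwa\'snicki and
Wszo{\l}a~\cite{KW} for more general operators. Our proof of
Theorem~\ref{th:simple} is of this kind. Frank, Lenzmann, and
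Silvestre~\cite{FLS} used a monotonicity formula to prove simplicity of
radial eigenvalues. They, and later Fall and Weth~\cite{FW}, counted the
sign changes of second radial eigenfunctions by continuation.
Zhang~\cite{Zhang} recently obtained an exact nodal count on an interval.
None of these results is used below.

\section{An inequality that rules out a double node}\label{sec:key}

We write \(\zeta=\xi+i\eta\) and work in the strip
\(S=\{-\pi<\eta<0\}\). Its upper edge \(\RR\) will represent the free
surface, and its lower edge \(\RR-i\pi\) the walls.

\begin{lemma}[Key inequality]\label{lem:key}
Let \(\Psi\) be holomorphic in \(S\), continuous and bounded on
\(\overline S\), and real on the lower edge.
\begin{enumerate}
\item If \(r\in\RR\) and \(\Psi(\zeta)=O(|\zeta-r|)\) as \(\zeta\to r\) in
\(\overline S\), then
\begin{equation}\label{eq:key}
 \int_\RR\frac{\im\bigl(\Psi(\xi)^2\bigr)}{\sinh(\xi-r)}\dd\xi
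 =\pi\,\Psi(r-i\pi)^2\ge0.
\end{equation}
\item If \(\Psi(\zeta)=O(e^{-\theta\xi})\) in \(\overline S\) as
\(\xi\to+\infty\), for some \(\theta>\frac12\), then
\begin{equation}\label{eq:key-end}
 \int_\RR e^\xi\im\bigl(\Psi(\xi)^2\bigr)\dd\xi=0.
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
By Schwarz reflection in the lower edge, \(\Psi\) extends holomorphically
to \(\{-2\pi<\eta<0\}\) and continuously to its closure, with
\(\Psi(\overline\zeta-2\pi i)=\overline{\Psi(\zeta)}\). Put \(h=k\Psi^2\),
where \(k(\zeta)=1/\sinh(\zeta-r)\) in the first case and
\(k(\zeta)=e^\zeta\) in the second. Both kernels are \(2\pi i\)-periodic and
real on \(\RR\), so \(h(\xi-2\pi i)=\overline{h(\xi)}\). In both cases
\(h\) decays exponentially as \(|\xi|\to\infty\), uniformly in \(\eta\).

In the first case, the poles of \(k\) in the closed doubled strip are \(r\),
\(r-i\pi\), and \(r-2\pi i\). By hypothesis, \(h\) tends to zero at the
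first and the last of them. At \(r-i\pi\) its residue is
\(-\Psi(r-i\pi)^2\). Applying the residue theorem to long rectangles, we get
\[
 -2i\int_\RR\im h(\xi)\dd\xi
 =\int_\RR\bigl(h(\xi-2\pi i)-h(\xi)\bigr)\dd\xi
 =-2\pi i\,\Psi(r-i\pi)^2.
\]
Since \(\Psi(r-i\pi)\) is real, this is~\eqref{eq:key}. In the second case
there are no poles, and the same computation gives~\eqref{eq:key-end}.
\end{proof}

\begin{remark}
Let \(\Lambda\) be the Dirichlet-to-Neumann operator of \(S\) with a Neumann
condition on the lower edge. In the variable \(x=e^\xi\), it is formally the
function \(-D\tan(\pi D)\) of the Euler operator. Inequality~\eqref{eq:key}
says that \(\int DU\cdot\Lambda U/\sinh(\xi-r)\dd\xi\le0\) when \(DU\) and
\(\Lambda U\) vanish at \(\xi=r\). This is the counterpart of the inequality
\(\int_0^rv\,D^sv\dd x/x\le0\) of~\cite{KM}, which holds for \(1\le s\le2\)
when \(v(0)=v(r)=0\).
\end{remark}

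\section{The sloshing problem on a strip}\label{sec:strip}

\subsection{The weight of a container}
Call a positive function \(w\in C^\infty(\RR)\) an \emph{admissible weight}
if, for some constants \(C_0,c_0>0\),
\begin{equation}\label{eq:admissible}
 |w'(\xi)|\le w(\xi)\le C_0e^{-c_0|\xi|},\qquad \xi\in\RR.
\end{equation}
The admissible weights form a convex set, which is invariant under
\(\xi\mapsto-\xi\).

We shall use Bieberbach's theorem~\cite[Theorem~2.2]{Duren}: every univalent
function \(\phi\) on the unit disk satisfies \(|\phi''(0)|\le4|\phi'(0)|\).

\begin{proposition}\label{prop:weight}
For every container \(W\), there is a conformal map \(g\) of \(S\) onto
\(W\) that extends conformally across \(\RR\), maps \(\RR\) increasingly
onto \(F\), and for which \(w=g'|_\RR\) is an admissible weight.
\end{proposition}

\begin{proof}
Let a star denote reflection in the real axis, and put
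\(\Omega=W\cup F\cup W^*\). Choose an open isosceles triangle
\(T\subset W\) with base \(F\), and let \(R=T\cup F\cup T^*\) be the
corresponding rhombus. The sets \(W\), \(R\), and \(W^*\) are open and simply
connected. The intersections \(W\cap R=T\) and \((W\cup R)\cap W^*=T^*\) are
connected. Hence \(\Omega\) is a simply connected domain, and
\(\Omega\cap\RR=F\).

Let \(g\) be the conformal map of \(\{|\eta|<\pi\}\) onto \(\Omega\) with
\(g(0)=(a+b)/2\) and \(g'(0)>0\). By uniqueness,
\(g(\overline\zeta)=\overline{g(\zeta)}\). As \(g\) is injective,
\(g(\zeta)\) is real exactly when \(\zeta\) is real. It follows that
\(g(\RR)=F\), that \(w=g'>0\) on \(\RR\), and that \(g(S)=W\).

For fixed \(\xi\in\RR\), the function
\[
 \phi(z)=g\Bigl(\xi+2\log\frac{1+z}{1-z}\Bigr)
 =g(\xi)+4w(\xi)z+8w'(\xi)z^2+\cdots
\]
maps the unit disk conformally onto \(\Omega\). Bieberbach's theorem gives
\(|w'(\xi)|\le w(\xi)\).

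Next, apply the Schwarz lemma to \(\phi^{-1}\) on the largest disk in
\(\Omega\) centered at \(g(\xi)\). Since \(R\subset\Omega\), we obtain
\[
 4g'(\xi)\ge\dist(g(\xi),\partial\Omega)
 \ge4c_0\min\{g(\xi)-a,\,b-g(\xi)\}
\]
for some \(c_0>0\). Therefore \(b-g(\xi)=O(e^{-c_0\xi})\) as
\(\xi\to+\infty\). The bound \(w'\ge-w\) yields
\(w(t)\ge w(\xi)e^{\xi-t}\) for \(t\ge\xi\), and so
\[
 w(\xi)\le\int_\xi^\infty w(t)\dd t=b-g(\xi)=O(e^{-c_0\xi}).
\]
The estimate at \(-\infty\) is obtained in the same way.
\end{proof}

Write \(\HH=\HH(S)\), and denote by \(U(\xi)\) the trace of \(U\in\HH\) on
the upper edge. The Dirichlet integral is conformally invariant. Hence the
substitution \(U=u\circ g\) maps \(\HH(W)\) onto \(\HH\) and
turns~\eqref{eq:weak} into
\begin{equation}\label{eq:strip}
 \int_S\nabla U\cdot\nabla\varphi\dd\xi\dd\eta=\nu\int_\RR wU\varphi\dd\xi
 \qquad\text{for all }\varphi\in\HH.
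\end{equation}
From now on we study~\eqref{eq:strip} for an arbitrary admissible weight.

\subsection{The eigenvalues}
Put \(E(U)=\int_S|\nabla U|^2\), and equip \(\HH\) with the Hilbert norm
given by \(\|U\|^2=E(U)+\int_0^1U(\xi)^2\dd\xi\). The means of \(U\) over
two vertical cross-sections at distance \(d\) differ by at most
\((dE(U)/\pi)^{1/2}\). Together with Poincar\'e's inequality, this gives
\begin{equation}\label{eq:local}
 \|U\|_{H^1(Q_\xi)}\le C(1+|\xi|)^{1/2}\|U\|,
 \qquad Q_\xi=(\xi-2,\xi+2)\times(-\pi,0).
\end{equation}
The trace map on a rectangle is compact and \(w\) decays exponentially.
Therefore the form \(B_w(U)=\int_\RR wU^2\) is compact on \(\HH\), and
\((E+B_w)^{1/2}\) is an equivalent norm. By the spectral theorem, the
eigenvalues of~\eqref{eq:strip} form a sequence
\(0=\nu_0<\nu_1\le\cdots\to\infty\), where
\begin{equation}\label{eq:minmax}
 \frac1{1+\nu_n}=\max_{\substack{X\subset\HH\\ \dim X=n+1}}\
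 \min_{U\in X\setminus\{0\}}\frac{B_w(U)}{E(U)+B_w(U)}.
\end{equation}
The eigenfunctions for \(\nu_0\) are the constants.

Let \(w_0,w_1\) be admissible and \(w_t=(1-t)w_0+tw_1\) for \(0\le t\le1\).
The corresponding norms are equivalent uniformly in \(t\), so the quotient
in~\eqref{eq:minmax} is Lipschitz in \(t\), uniformly in \(U\). Thus each
\(\nu_n\) depends continuously on \(t\).

\subsection{The complex potential}

\begin{proposition}\label{prop:potential}
Let \(w\) be admissible, and let \(U\) solve~\eqref{eq:strip} with
\(\nu>0\). Then \(U\) is the real part of a holomorphic function
\(\Phi=U+iV\) that is smooth on \(\overline S\) and real on the lower edge.
On the upper edge,
\begin{equation}\label{eq:boundary}
 V'=-\nu wU,\qquad \Phi'=U'-i\nu wU.
\end{equation}
Furthermore, the following assertions hold.
\begin{enumerate}
\item There are \(C,\delta>0\), depending only on \(C_0\), \(c_0\), and an
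upper bound for \(\nu\), such that
\begin{equation}\label{eq:decay}
 |\Phi'(\zeta)|\le Ce^{-\delta|\xi|}\|U\|,\qquad\zeta\in\overline S.
\end{equation}
In particular, \(\Phi\) is bounded. As \(\xi\to\pm\infty\), uniformly in
\(\eta\), the function \(U\) has limits \(U(\pm\infty)\) and \(V\) tends to
zero.
\item If \(U(+\infty)=0\), then \(U\) and \(\Phi'\) are \(O(e^{-3\xi/4})\)
in \(\overline S\) as \(\xi\to+\infty\).
\end{enumerate}
\end{proposition}

\begin{proof}
The function \(U\) is harmonic. In the weak sense, it satisfies
\(U_\eta=\nu wU\) on the upper edge and \(U_\eta=0\) on the lower edge. The
coefficient \(\nu w\) is smooth, and it is bounded in \(C^1(\RR)\)
by~\eqref{eq:admissible}. Standard boundary regularity for the Neumann
problem~\cite{ADN} and~\eqref{eq:local} show that
\(U\in C^\infty(\overline S)\) and
\begin{equation}\label{eq:holder}
 \|U\|_{C^{1,1/2}([\xi-1,\xi+1]\times[-\pi,0])}
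 \le C\|U\|_{H^1(Q_\xi)}\le C(1+|\xi|)^{1/2}\|U\|.
\end{equation}
A harmonic conjugate \(V\) satisfies \(V_\xi=-U_\eta\). It is therefore
constant on the lower edge, and we take this constant to be zero. The same
equation on the upper edge gives~\eqref{eq:boundary}.

\medskip
Put \(f=\nu wU\) on \(\RR\) and \(\delta=\frac12\min\{c_0,1\}\).
By~\eqref{eq:admissible} and~\eqref{eq:holder},
\[
 |f(t)|+|f'(t)|\le Ce^{-\delta|t|}\|U\|.
\]
Taking \(\varphi=1\) in~\eqref{eq:strip} shows that \(\int_\RR f=0\). Hence
the two integrals
\[
 G(\zeta)=\frac1{2\pi}\int_\RR f(t)\coth\frac{t-\zeta}2\dd t
 =\frac1\pi\int_\RR\frac{f(t)}{1-e^{\zeta-t}}\dd t
\]
define the same holomorphic function in \(S\). It is real on the lower
edge. By Plemelj's formula, it extends continuously to the upper edge,
where \(\im G=-f\).

The kernel \(1/(1-e^{\zeta-t})\) is \(O(e^{t-\xi})\) for \(t\le\xi-1\) and
bounded for \(t\ge\xi+1\). In between, it equals \((t-\zeta)^{-1}+O(1)\),
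and
\[
 \Bigl|\int_{\xi-1}^{\xi+1}\frac{f(t)}{t-\zeta}\dd t\Bigr|
 \le\pi|f(\xi)|+2\max_{|t-\xi|\le1}|f'(t)|.
\]
Consequently, for \(0<\theta<1\),
\begin{equation}\label{eq:implication}
 |f(t)|+|f'(t)|\le Ae^{-\theta t}\ \text{ on }\RR
 \quad\Longrightarrow\quad
 |G(\zeta)|\le C_\theta Ae^{-\theta\xi}\ \text{ on }\overline S.
\end{equation}
This implication and its mirror image give
\(|G(\zeta)|\le Ce^{-\delta|\xi|}\|U\|\).

The difference \(\Phi'-G\) is real on both edges, and it is
\(O((1+|\xi|)^{1/2})\) by~\eqref{eq:holder}. Repeated reflection extends it
to an entire function with the same bound, so it is constant. The constant
is zero because \(\Phi'\) and \(G\) belong to \(L^2(S)\). Thus \(\Phi'=G\),
which proves~\eqref{eq:decay}. It follows that \(\Phi\) has limits as
\(\xi\to\pm\infty\), uniformly in \(\eta\). They are real because \(\Phi\)
is real on the lower edge.

\medskip
Finally, let \(U(+\infty)=0\), and suppose that
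\(\Phi'=O(e^{-\theta\xi})\) as \(\xi\to+\infty\) for some \(\theta>0\).
Integration from \(+\infty\) gives \(U=O(e^{-\theta\xi})\), whence
\(|f|+|f'|=O(e^{-(\theta+c_0)t})\) as \(t\to+\infty\).
By~\eqref{eq:implication}, we may replace \(\theta\) by
\(\min\{\theta+c_0,\frac34\}\). Starting from \(\theta=\delta\), we reach
\(\frac34\) in finitely many steps.
\end{proof}

\section{Contact points and simplicity of the spectrum}\label{sec:simple}

\begin{proposition}\label{prop:ends}
Let \(w\) be admissible. Every eigenfunction \(U\) of~\eqref{eq:strip}
satisfies \(U(+\infty)\ne0\) and \(U(-\infty)\ne0\). In particular, every
eigenvalue of~\eqref{eq:strip} is simple.
\end{proposition}

\begin{proof}
We may assume that \(\nu>0\). Suppose that \(U(+\infty)=0\). By
Proposition~\ref{prop:potential}, the second part of Lemma~\ref{lem:key}
applies to \(\Psi=\Phi'\). By~\eqref{eq:boundary}, we have
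\(\im(\Psi^2)=-\nu w(U^2)'\) on \(\RR\). Therefore
\[
 0=-\int_\RR e^\xi w\,(U^2)'\dd\xi=\int_\RR e^\xi(w+w')\,U^2\dd\xi.
\]
There are no boundary terms, since \(e^\xi wU^2\) is \(O(e^{-\xi/2})\) at
\(+\infty\) and \(O(e^\xi)\) at \(-\infty\).

The function \(w+w'\) is nonnegative by~\eqref{eq:admissible}. Its integral
equals \(\int_\RR w>0\), so it is positive on some interval. On that
interval \(U=0\), and then \(\Phi'=0\) there by~\eqref{eq:boundary}. By
reflection and the identity theorem, \(\Phi'\) vanishes identically. Thus
\(U\equiv0\), a contradiction. The assertion at \(-\infty\) follows on
replacing \(\xi\) by \(-\xi\).

The linear functional \(U\mapsto U(+\infty)\) is therefore injective on
each eigenspace, and each eigenspace has dimension one.
\end{proof}

Propositions~\ref{prop:weight} and~\ref{prop:ends} prove
Theorem~\ref{th:simple}.

\section{The number of nodes}\label{sec:nodes}

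We first exclude multiple zeros on the free surface. We then count the
zeros by deforming the weight to that of a square tank.

\begin{proposition}\label{prop:collision}
Let \(w\) be admissible, let \(U\) be an eigenfunction
of~\eqref{eq:strip} with \(\nu>0\), and let \(\Phi=U+iV\) be as in
Proposition~\ref{prop:potential}. Then all zeros of \(U|_\RR\) and of
\(V|_\RR\) are simple.
\end{proposition}

\begin{proof}
We treat the two functions together. Let
\[
 (\Psi,Y,p)=(\Phi',\,U,\,\nu w)
 \qquad\text{or}\qquad
 (\Psi,Y,p)=\Bigl(\Phi,\,V,\,\frac1{\nu w}\Bigr).
\]
In either case \(\Psi\) is smooth and bounded on \(\overline S\) and real on
the lower edge. By~\eqref{eq:admissible} and~\eqref{eq:boundary}, on \(\RR\)
we have
\[
 p>0,\qquad|p'|\le p,\qquad\im(\Psi^2)=-p\,(Y^2)'.
\]
Moreover, \(Y|_\RR\) is not identically zero, by
Proposition~\ref{prop:ends} and~\eqref{eq:boundary}.

Assume that \(Y(r)=Y'(r)=0\) at a point \(r\in\RR\). Then \(\Psi(r)=0\)
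by~\eqref{eq:boundary}, and~\eqref{eq:key} gives
\begin{equation}\label{eq:sign}
 I:=-\int_\RR\frac{p\,(Y^2)'}{\sinh(\xi-r)}\dd\xi\ge0.
\end{equation}
We integrate by parts on \((-\infty,r)\) and on \((r,\infty)\). The boundary
term \(pY^2/\sinh(\xi-r)\) tends to zero at \(r\), since
\(Y^2=O((\xi-r)^4)\). It also tends to zero at \(\pm\infty\). Indeed, in the
first case \(pY^2\) is bounded, and in the second case
\(p(\xi)\le p(0)e^{|\xi|}\) and \(Y\to0\). Hence
\[
 I=\int_\RR\frac{p'\sinh(\xi-r)-p\cosh(\xi-r)}{\sinh^2(\xi-r)}\,Y^2\dd\xi
 \le-\int_\RR\frac{p\,e^{-|\xi-r|}}{\sinh^2(\xi-r)}\,Y^2\dd\xi<0,
\]
where we used \(|p'|\le p\) and \(\cosh t-|\sinh t|=e^{-|t|}\). This
contradicts~\eqref{eq:sign}.
\end{proof}

\begin{proposition}\label{prop:count}
Let \(w\) be admissible and \(n\ge1\). If \(U\) is an eigenfunction
of~\eqref{eq:strip} for \(\nu_n\), then \(U\) has exactly \(n\) zeros on
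\(\RR\), and \(V\) has exactly \(n-1\).
\end{proposition}

\begin{proof}
For the square \((0,1)\times(-1,0)\) with \(F=(0,1)\), separation of
variables gives
\[
 \nu_n=n\pi\tanh(n\pi),\qquad u_n+iv_n=\cos\bigl(n\pi(z+i)\bigr).
\]
On \(F\), the functions \(u_n\) and \(v_n\) are multiples of
\(\cos n\pi x\) and \(\sin n\pi x\). The assertion thus holds for the weight
\(w_0\) that Proposition~\ref{prop:weight} assigns to the square.

Put \(w_t=(1-t)w_0+tw\) for \(0\le t\le1\). These weights
satisfy~\eqref{eq:admissible} with common constants, and their \(n\)-th
eigenvalue \(\nu_n(t)\) is positive and continuous in \(t\). Let \(N(t)\) be
the pair formed by the numbers of real zeros of \(U\) and \(V\) for this
eigenvalue. It is well defined because the eigenvalue is simple. We show
that \(N\) is locally constant. For this it suffices to prove that every
sequence \(t_j\to t_*\) in \([0,1]\) has a subsequence along which
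\(N(t_j)=N(t_*)\).

\smallskip
Choose eigenfunctions \(U_j\) for \(\nu_n(t_j)\) with \(\|U_j\|=1\), and let
\(\Phi_j=U_j+iV_j\). By~\eqref{eq:holder} and the Arzel\`a--Ascoli theorem,
along a subsequence \(\Phi_j\) converges in \(C^1\) on compact subsets of
\(\overline S\) to some \(\Phi_*=U_*+iV_*\). The bound~\eqref{eq:decay}
holds uniformly in \(j\). Hence \(\Phi_j\to\Phi_*\) uniformly on
\(\overline S\), and \(U_j\to U_*\) in \(\HH\). Passing to the limit
in~\eqref{eq:strip}, we see that \(U_*\) is an eigenfunction for
\(\nu_n(t_*)\), with \(\|U_*\|=1\).

\smallskip
By Proposition~\ref{prop:ends}, there is an \(L>0\) such that \(|U_*(\xi)|\)
is bounded away from zero for \(|\xi|\ge L\). For large \(j\), the function
\(U_j\) has no zeros there either. By~\eqref{eq:boundary}, the functions
\(V_*\) and \(V_j\) are then strictly monotone on \((-\infty,-L]\) and on
\([L,\infty)\). They tend to zero at infinity, so they do not vanish on
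these half-lines.

In \((-L,L)\), the zeros of \(U_*\) and \(V_*\) are simple by
Proposition~\ref{prop:collision}. They are therefore finite in number, and
their numbers are unchanged by small perturbations in \(C^1[-L,L]\). Thus
\(N(t_j)=N(t_*)\) for large \(j\) in the subsequence.

\smallskip
It follows that \(N(1)=N(0)=(n,n-1)\).
\end{proof}

\section{Strict interlacing and the fundamental mode}\label{sec:inter}

\begin{proof}[Proof of Theorem~\ref{th:nodes}]
Take \(g\) and \(w\) from Proposition~\ref{prop:weight}, and put
\(U=u_n\circ g\). By~\eqref{eq:boundary} and \(V(-\infty)=0\), we have
\(V=v_n\circ g\). The map \(g\colon\RR\to F\) is an increasing
diffeomorphism. Hence Propositions~\ref{prop:collision}
and~\ref{prop:count} give the numbers of zeros in assertions~2 and~3, as
well as their simplicity.

The limits of \(u_n(\cdot,0)\) at \(a\) and \(b\) are \(U(-\infty)\) and
\(U(+\infty)\), which are nonzero by Proposition~\ref{prop:ends}. Between
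them the sign changes exactly \(n\) times. This proves assertion~1.

The function \(v_n(\cdot,0)\) extends continuously to \([a,b]\) and vanishes
at the \(n+1\) points \(a,x_1',\ldots,x_{n-1}',b\). Its derivative is
\(-\nu_nu_n(\cdot,0)\). By Rolle's theorem, each of the \(n\) open intervals
between these points contains a zero of \(u_n(\cdot,0)\). There are only
\(n\) such zeros, so each interval contains exactly one.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
For \(n=1\), the harmonic function \(V=v_1\circ g\) has no zeros on the
upper edge of \(S\). It vanishes on the lower edge and tends to zero as
\(|\xi|\to\infty\). By the maximum principle, it has no zeros in \(S\).

If the container is symmetric, then \(u_n(-x,y)\) is also an eigenfunction
for \(\nu_n\). By Theorem~\ref{th:simple}, it equals \(\pm u_n(x,y)\). For
\(n\ge1\) the sign is \((-1)^n\), by the first assertion of
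Theorem~\ref{th:nodes}, and \(u_0\) is constant.
\end{proof}

\section{Tanks with a submerged body}\label{sec:block}

The domain \(W_\varepsilon\) in~\eqref{eq:block} is bounded, Lipschitz, and
symmetric, so its sloshing problem splits into an even and an odd part.
Consider the Rayleigh quotient
\(\int_{W_\varepsilon}|\nabla u|^2\big/\int_Fu^2\). Let
\(\nu^{\rm e}(\varepsilon)\) be its minimum over functions that are even in
\(x\) and have mean zero on \(F\), and let \(\nu^{\rm o}(\varepsilon)\) be
its minimum over odd functions. Both numbers are eigenvalues, and
\(\nu_1=\min\{\nu^{\rm e},\nu^{\rm o}\}\).

\begin{proposition}\label{prop:block}
We have \(\nu^{\rm o}(\frac14)<\nu^{\rm e}(\frac14)\), whereas
\(\nu^{\rm e}(\varepsilon)<\nu^{\rm o}(\varepsilon)\) for all sufficiently
small \(\varepsilon\).
\end{proposition}

\begin{proof}
\emph{Case 1: \(\varepsilon=\frac14\).}
The test function \(e^{\pi y/2}\sin(\pi x/2)\) gives
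\(\nu^{\rm o}\le\pi/2\). Restricting an even function to the rectangle
\((-1,1)\times(-\frac14,0)\) does not increase its Dirichlet integral. The
first positive even eigenvalue of this rectangle is \(\pi\tanh(\pi/4)\).
Hence \(\nu^{\rm e}\ge\pi\tanh(\pi/4)>\pi/2\).

\medskip
\noindent\emph{Case 2: \(\varepsilon\to0\).}
Take the function equal to \(\cos\pi x\) in the layer
\((-\frac12,\frac12)\times(-\varepsilon,0)\) and to zero elsewhere, and
subtract its mean over \(F\). This test function gives
\begin{equation}\label{eq:even}
 \nu^{\rm e}(\varepsilon)\le\frac{\pi^2\varepsilon}{1-4/\pi^2}
 <2\pi^2\varepsilon.
\end{equation}

Now let \(u\) be odd with \(\int_{W_\varepsilon}|\nabla u|^2=1\). It has
mean zero on the fixed Lipschitz domain
\[
 W'=\bigl((-1,1)\times(-1,0)\bigr)\setminus
 \bigl([-\tfrac12,\tfrac12]\times[-\tfrac12,0]\bigr).
\]
By the Poincar\'e and trace inequalities,
\(\|u\|_{L^4(\partial W')}\le C\), with \(C\) independent of
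\(\varepsilon\). For \(|x|\le\frac12\), put
\(m(x)=\varepsilon^{-1}\int_{-\varepsilon}^0u(x,y)\dd y\). With norms taken
in \(L^2(-\frac12,\frac12)\), H\"older's inequality gives
\[
 \|m'\|\le\varepsilon^{-1/2},\qquad
 \|u(\cdot,0)-m\|\le\varepsilon^{1/2},\qquad
 |m(\tfrac12)|\le C\varepsilon^{-1/4}.
\]
The odd function \(m_0(x)=m(x)-2xm(\frac12)\) vanishes at \(0\) and
\(\pm\frac12\). Its derivative is \(m'\) minus the mean of \(m'\).
Wirtinger's inequality therefore yields
\(2\pi\|m_0\|\le\|m_0'\|\le\|m'\|\). The part of \(F\) with \(|x|>\frac12\)
lies in \(\partial W'\), so altogether
\[
 \|u\|_{L^2(F)}\le\frac1{2\pi\sqrt\varepsilon}+O(\varepsilon^{-1/4}).
\]
Thus \(\nu^{\rm o}(\varepsilon)\ge(4\pi^2-o(1))\varepsilon\). Comparison
with~\eqref{eq:even} finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:block}]
A piecewise linear change of the variable \(y\) maps \(W_\varepsilon\) onto
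\(W_{\varepsilon'}\), and its slopes tend to one as
\(\varepsilon'\to\varepsilon\). Hence \(\nu^{\rm e}\) and \(\nu^{\rm o}\)
are continuous on \((0,\frac14]\). By Proposition~\ref{prop:block}, they
coincide for some \(\varepsilon\in(0,\frac14)\). For this value, \(\nu_1\)
has both an even and an odd eigenfunction, so \(\nu_1=\nu_2\).

For small \(\varepsilon\), we have \(\nu_1=\nu^{\rm e}<\nu^{\rm o}\), and
every eigenfunction for \(\nu_1\) is even. Its trace on \(F\) is nonzero and
has mean zero, so it changes sign in each of the intervals \((-1,0)\) and
\((0,1)\).
\end{proof}

\end{document}
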